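\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Odd}{\mathrm{Odd}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}

\title{Nonsingular bilinear maps and real matrix spaces of large size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
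We prove that for fixed $r$ and all sufficiently large $s$ the least $n$ admitting a nonsingular bilinear map $\bR^r\times\bR^s\to\bR^n$ equals the lower bound given by the generalized vector field problem. In fact, every real vector bundle over $\RP^{r-1}$ is the cokernel of such a map. This follows from a more general theorem: after stabilization, the linear maps from a sphere to the real matrices of bounded corank have the same homotopy groups as all odd continuous maps. The theorem covers rectangular, symmetric and skew-symmetric matrices. We also use it to characterize the sizes of real matrix spaces of constant rank and to prove the converse of the odd degree theorem for rectangular and skew-symmetric matrices, in both cases for fixed corank and large size.
\end{abstract}

\maketitle

\section*{Introduction}

A bilinear map $f:\bR^r\times\bR^s\to\bR^n$ is \emph{nonsingular} if $f(x,y)=0$ implies $x=0$ or $y=0$. The least $n$ for which such a map exists is denoted by $r\#s$. The problem of finding this number goes back to Hopf and Stiefel (\cite{Ho,Sti}) and is still open, see~\cite[Chapter 12]{Sh} for a survey. Its lower bounds come from topology. A nonsingular map embeds the sum of $s$ copies of the Hopf line bundle $\xi$ over $\RP^{r-1}$ into the trivial bundle of rank $n$, and deciding when a continuous embedding of this kind exists is known as the \emph{generalized vector field problem} (\cite{L2}). The upper bounds come from particular families of maps, many of them built from the octonions (\cite{L1,Mi,Ad,DL}). In~\cite{L3} Lam obtains further families with the help of homotopy theory.

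The central question is how far the topological bound is from the truth. For $n=s$ it is exact by the theorem of Adams (\cite{A,ALP}), and small values of $n-s$ are treated in~\cite{BF}. On the other hand, Gitler and Lam showed in~\cite{GL} that the algebraic and the topological problems are not equivalent in general. In this paper we prove that for every $r$ the topological bound is exact for all but finitely many $s$. We obtain this from a statement about linear spaces of matrices which has other consequences as well.

Let us introduce the objects involved, postponing the details to Section~\ref{preliminaries}. Fix $a,b\ge1$ and let $V_k$ be the space of real $(k+a)\times(k+b)$ matrices. Alternatively, fix $q\ge1$ and let $V_k$ be the space of symmetric, or of skew-symmetric, real matrices of size $k+q$. Let $\Odd_k$ be the space of odd continuous maps $S^{r-1}\to V_k$ all values of which have rank greater than $k$, and let $\Lin_k\subset\Odd_k$ consist of the linear ones. Taking the direct sum with a fixed invertible Hurwitz--Radon block of size $p$ maps $\Odd_k$ to $\Odd_{k+p}$ and $\Lin_k$ to $\Lin_{k+p}$. Section~\ref{linearization} is devoted to the following result.

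\begin{introthm}[cf.\ Theorem~\ref{main}]\label{thma}
The inclusions $\Lin_{k+tp}\subset\Odd_{k+tp}$ induce a bijection of path components and isomorphisms of all homotopy groups in the limit $t\to\infty$. For all sufficiently large $k$ the space $V_k$ contains an $r$-dimensional subspace without nonzero matrices of rank at most $k$ if and only if $\Odd_k$ is nonempty.
\end{introthm}

When $b=1$ the space $\Lin_k$ is a space of nonsingular bilinear maps. It is remarked in~\cite{Ha} that the structure of such spaces appears not to have been studied.

The proof trades the degree of a polynomial matrix for its size. This device is old: it is Higman's linearization (\cite{Hi}), it is combined with polynomial approximation in the Atiyah--Bott proof of the periodicity theorem (\cite{AB}), and it underlies the realization of noncommutative rational functions as Schur complements (see~\cite{HMV}). The usual linearization inserts identity blocks and so produces affine matrices, which are of no use here. We insert Hurwitz--Radon blocks instead. They are linear and invertible, and on the unit sphere the entries of their inverses include all the coordinate functions.

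In Section~\ref{bilinear} we turn to bilinear maps. Let $\la$ be the class of $\xi$ in the reduced group $\widetilde{KO}(\RP^{r-1})$. The \emph{geometric dimension} $\gd(\alpha)$ of an element $\alpha$ of this group is the least rank of a bundle representing it.

\begin{introthm}[cf.\ Theorem~\ref{mainbilinear}]\label{thmb}
Every real vector bundle over $\RP^{r-1}$ is the cokernel of a nonsingular bilinear map. For every $r$ there exists $s_0$ such that
\[r\#s=s+\gd(-s\la)\quad\text{for all }s\ge s_0.\]
\end{introthm}

Thus bilinear maps determine the geometric dimension of every stable bundle over a real projective space and, in particular, the immersion dimension of that space (Corollary~\ref{immersions}). In the same section we consider linear spaces of real matrices of constant rank. These were studied through their kernel and cokernel bundles in~\cite{Me,LY}. We show that the resulting necessary condition is sufficient once the size is large (Theorem~\ref{constantrank}).

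Section~\ref{odddegree} deals with the \emph{odd degree theorem}. Suppose that the complex projective variety of matrices of rank at most $k$ has codimension $\nu$ and odd degree. Then every $(\nu+1)$-dimensional real subspace contains a nonzero matrix of rank at most $k$. The papers~\cite{FFL,FK} apply this fact and analyze the parity of the degrees, while~\cite{FL} gives a weaker conclusion in certain cases of even degree. We show that for large matrices the parity assumption can never be dropped.

\begin{introthm}[cf.\ Theorem~\ref{mainparity}]\label{thmc}
Consider rectangular matrices with $a,b$ fixed, or skew-symmetric matrices with $q\ge2$ fixed and $k$ even. For all sufficiently large $k$ the following are equivalent: every $(\nu+1)$-dimensional subspace of $V_k$ contains a nonzero matrix of rank at most $k$; the variety of such matrices has odd degree.
\end{introthm}

Two limitations should be stated. We do not obtain explicit values for the thresholds in these theorems, so they say nothing about any one given size. We also do not compute geometric dimensions: Theorem~\ref{thmb} shows that for large $s$ nothing else remains to be computed.

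\section{Preliminaries}\label{preliminaries}

\subsection{Odd maps and bundles over projective spaces}

Fix $r\ge2$ and let $S\subset\bR^r$ be the unit sphere. A continuous map $F$ from $S$ to a real vector space is \emph{odd} if $F(-x)=-F(x)$. We call it \emph{linear} if it is the restriction of a linear map on $\bR^r$. A \emph{linear matrix} is a matrix of real linear forms in $x_1,\dots,x_r$. Standard basis vectors are denoted by $e_i$ in every coordinate space.

Let $\xi$ be the tautological line bundle over $\RP^{r-1}$. An odd map $F:S\to\Mat_{m\times n}(\bR)$ is the same thing as a morphism from $n\xi=\xi\otimes\bR^n$ to the trivial bundle $\bR^m$: the morphism sends $x\otimes y$ to $F(x)y$. If $F$ has constant rank, then its \emph{kernel} and \emph{cokernel} are the corresponding bundles over $\RP^{r-1}$. Their isomorphism classes do not change under homotopies through odd maps of the same constant rank.

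For a real vector bundle $E$ over $\RP^{r-1}$ write $[E]$ for its class in $\widetilde{KO}(\RP^{r-1})$, so that $\la=[\xi]$. Set $N=2^{\varphi}$, where $\varphi$ is the number of integers in $[1,r-1]$ congruent to $0$, $1$, $2$ or $4$ modulo $8$. The following facts are classical.

\begin{theorem}\label{classical}
\hfill
\begin{enumerate}[label=(\alph*)]
\item (Hurwitz and Radon, see~\cite{Sh}.) There exists a linear $N\times N$ matrix $\gamma$ such that $\gamma(x)$ is orthogonal for all $x\in S$.
\item (\cite[Theorem 7.4]{A}.) The group $\widetilde{KO}(\RP^{r-1})$ is cyclic of order $N$ and is generated by $\la$.
\item (See~\cite{Hu}.) A stably trivial real vector bundle over a finite CW complex is trivial if its rank exceeds the dimension of the complex.
\end{enumerate}
\end{theorem}

The map $x\mapsto\gamma(x)e_1$ is a linear isometric embedding of $\bR^r$ into $\bR^N$. After multiplying $\gamma$ on the left by a constant orthogonal matrix we may assume that its first column is $(x_1,\dots,x_r,0,\dots,0)^T$. We fix such a $\gamma$. Since $\gamma^{-1}=\gamma^T$ on $S$, we have
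\begin{equation}\label{inverse}
e_1^T\gamma(x)^{-1}e_j=x_j\qquad\text{for }x\in S,\ 1\le j\le r.
\end{equation}

\begin{proposition}\label{topological}
Let $E$ be a bundle of rank $e$ over $\RP^{r-1}$. If $E$ is the cokernel of an odd map $S\to\Mat_{(s+e)\times s}(\bR)$ of constant rank $s$, then $[E]=-s\la$. The converse holds when $s\ge r$.
\end{proposition}
\begin{proof}
Such a map exists if and only if $s\xi\oplus E$ is trivial. This implies $[E]=-s\la$. If $[E]=-s\la$ and $s\ge r$, then $s\xi\oplus E$ is trivial by part (c) of Theorem~\ref{classical}.
\end{proof}

\subsection{Series of matrix spaces}\label{series}

By a \emph{series} we mean one of the following sequences of real vector spaces $V_k$, $k\ge0$, together with a linear $p\times p$ matrix $\Gamma$.
\begin{enumerate}[label=(\roman*)]
\item The \emph{rectangular} series with parameters $a,b\ge1$. Here $V_k=\Mat_{(k+a)\times(k+b)}(\bR)$, $p=N$ and $\Gamma=\gamma$.
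\item The \emph{$\ep$-symmetric} series with parameter $q\ge1$, where $\ep=\pm1$. Here $V_k$ consists of the square matrices $M$ of size $k+q$ with $M^T=\ep M$, while $p=2N$ and
\[\Gamma=\begin{pmatrix}0&\ep\gamma^T\\ \gamma&0\end{pmatrix}.\]
\end{enumerate}

Let $U_k\subset V_k$ be the open set of matrices of rank greater than $k$. We denote by $\Odd_k$ the space of odd maps $S\to U_k$ with the uniform topology and by $\Lin_k$ its subspace of linear maps. Since $0\notin U_k$, the space $\Lin_k$ is nonempty exactly when $V_k$ has an $r$-dimensional subspace without nonzero matrices of rank at most $k$. The matrix $\Gamma(x)$ is invertible for $x\in S$. Therefore the block diagonal sum $\sigma F=F\oplus\Gamma$ defines a map of pairs
\[\sigma:(\Odd_k,\Lin_k)\to(\Odd_{k+p},\Lin_{k+p}).\]

Ranks will be computed with the Schur complement formula: for an invertible square matrix $M_{22}$ one has
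\begin{equation}\label{schur}
\rk\begin{pmatrix}M_{11}&M_{12}\\M_{21}&M_{22}\end{pmatrix}=\rk M_{22}+\rk\bigl(M_{11}-M_{12}M_{22}^{-1}M_{21}\bigr).
\end{equation}

\subsection{Determinantal varieties}\label{determinantal}

Consider a rectangular series with $k\ge1$, or a skew-symmetric series with $q\ge2$ and even $k\ge2$. Let $X_k$ be the projective variety of matrices of rank at most $k$ in the complexification of $V_k$. The facts below can be found in~\cite{HT} and~\cite[Sections 1 and 5]{FK}.

\begin{theorem}\label{degrees}
The variety $X_k$ is irreducible, and its smooth points are the matrices of rank exactly $k$.
\begin{enumerate}[label=(\alph*)]
\item In the rectangular case $X_k$ has codimension $\nu=ab$, and its degree is the number of plane partitions in an $a\times b\times k$ box.
\item In the skew-symmetric case $X_k$ has codimension $\nu=\binom q2$, and its degree is odd if and only if $k+q\equiv\pm q\pmod{2^{\lceil\log_22q\rceil}}$.
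\item If $\deg X_k$ is odd, then every $(\nu+1)$-dimensional subspace of $V_k$ contains a nonzero matrix of rank at most $k$.
\end{enumerate}
\end{theorem}

\section{Linear maps from odd maps}\label{linearization}

Throughout this section $r$ and a series are fixed. Our goal is the following theorem.

\begin{theorem}\label{main}
\hfill
\begin{enumerate}[label=(\alph*)]
\item Let $Z$ be a compact space and let $z\mapsto F_z$ be a continuous map $Z\to\Odd_k$. Then for some $t\ge0$ the map $z\mapsto\sigma^tF_z$ is homotopic in $\Odd_{k+tp}$ to a map with values in $\Lin_{k+tp}$. Moreover, for every $z$ with $F_z\in\Lin_k$ the whole path of $z$ under the homotopy lies in $\Lin_{k+tp}$.
\item For every $k$ and every $j\ge0$ the map
\[\varinjlim_t\pi_j(\Lin_{k+tp})\to\varinjlim_t\pi_j(\Odd_{k+tp})\]
is bijective. For $j\ge1$ the base points are the stabilizations of any linear map.
\item There exists $k_0$ such that for $k\ge k_0$ the space $\Lin_k$ is nonempty if and only if $\Odd_k$ is nonempty. For such $k$ this condition depends only on $k$ modulo $p$.
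\end{enumerate}
\end{theorem}

We prepare the proof with three lemmas. The first one replaces odd maps by polynomial ones while leaving linear maps untouched.

\begin{lemma}\label{approximation}
In the setting of part (a) there exist $d\ge1$ and maps $D_z,H_z:S\to V_k$, depending continuously on $z$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $D_z$ is linear, and the entries of $H_z$ are forms of degree $2d+1$.
\item The segment joining $F_z$ and $G_z=D_z+H_z$ lies in $\Odd_k$.
\item If $F_z$ is linear, then $D_z=F_z$ and $H_z=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a continuous map $f:S\to V_k$ set
\[(T_df)(x)=c_d\int_S(1+\langle x,y\rangle)^{2d+1}f(y)\,dy,\]
where the constant $c_d$ is chosen so that $T_d$ fixes constant maps. The kernels are nonnegative, and their mass outside any neighborhood of $y=x$ tends to $0$. Hence the operators $T_d$ have norm $1$ and $T_df\to f$ uniformly for every $f$. It follows that the convergence is uniform when $f$ ranges over a compact set of maps.

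If $f$ is odd, then the even powers of $\langle x,y\rangle$ contribute nothing to the integral. So $T_df$ is a sum of homogeneous polynomials of odd degrees at most $2d+1$. Multiplying them by powers of $|x|^2$, we see that $T_df$ is the restriction to $S$ of a unique homogeneous polynomial of degree $2d+1$.

Now put $D_z(x)=\sum_ix_iF_z(e_i)$ and $H_z=T_d(F_z-D_z)$. Properties (a) and (c) hold for every $d$. The values $F_z(x)$ form a compact subset of the open set $U_k$, and $G_z(x)\to F_z(x)$ uniformly on $Z\times S$. This gives (b) for large $d$.
\end{proof}

Call a linear $tN\times tN$ matrix a \emph{pivot} if it is block upper triangular with all $t$ diagonal blocks equal to $\gamma$. A pivot is invertible at every point of $S$, and a direct sum of pivots is a pivot. Scaling the off-diagonal blocks to zero connects any pivot to $\gamma^{\oplus t}$ through pivots.

\begin{lemma}\label{monomial}
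For every monomial $\mu$ in $x_1,\dots,x_r$ of degree $2d+1\ge3$ there exist a pivot $A_\mu$ of size $dN$, a linear row $b_\mu$ and a linear column $c_\mu$ such that $b_\mu A_\mu^{-1}c_\mu=\mu$ on $S$.
\end{lemma}
\begin{proof}
Write $\mu=x_{i_0}x_{j_1}x_{i_1}\cdots x_{j_d}x_{i_d}$. For $1\le l\le d-1$ consider the linear $N\times N$ matrix $E_l=x_{i_l}e_{j_l}e_1^T$ and set
\[A_\mu=\begin{pmatrix}\gamma&-E_1&&\\&\gamma&\ddots&\\&&\ddots&-E_{d-1}\\&&&\gamma\end{pmatrix},\quad
b_\mu=\begin{pmatrix}x_{i_0}e_1^T&0&\cdots&0\end{pmatrix},\quad
c_\mu=\begin{pmatrix}0\\\vdots\\0\\x_{i_d}e_{j_d}\end{pmatrix}.\]
The upper right block of $A_\mu^{-1}$ equals $\gamma^{-1}E_1\gamma^{-1}\cdots E_{d-1}\gamma^{-1}$. Therefore
\[b_\mu A_\mu^{-1}c_\mu=x_{i_0}\prod_{l=1}^d\bigl(e_1^T\gamma^{-1}e_{j_l}\bigr)x_{i_l},\]
which equals $\mu$ on $S$ by~\eqref{inverse}.
\end{proof}

\begin{example}
Let $r=2$, so that $N=2$ and $\gamma$ is the matrix of multiplication by $x_1+\sqrt{-1}\,x_2$. For $\mu=x_1x_2^2$ with $i_0=1$ and $j_1=i_1=2$ the construction gives
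\[\begin{pmatrix}0&b_\mu\\-c_\mu&A_\mu\end{pmatrix}=\begin{pmatrix}0&x_1&0\\0&x_1&-x_2\\-x_2&x_2&x_1\end{pmatrix}.\]
This matrix has determinant $x_1x_2^2$ and the pivot has determinant $x_1^2+x_2^2$. So the Schur complement of the pivot is indeed $\mu$ on the unit circle.
\end{example}

\begin{lemma}\label{universal}
For any $d,m,n\ge1$ there exist a pivot $A$ of some size $tN$ and a linear $tN\times n$ matrix $C$ with the following property. For every $m\times n$ matrix $H$ of forms of degree $2d+1$ there is a linear $m\times tN$ matrix $B_H$, depending linearly on $H$, such that
\[B_HA^{-1}C=H\quad\text{on }S.\]
\end{lemma}
\begin{proof}
We use blocks indexed by the pairs $(\mu,l)$, where $\mu$ is a monomial of degree $2d+1$ and $1\le l\le n$. Let $A$ be block diagonal with $A_\mu$ in position $(\mu,l)$, and let the corresponding block row of $C$ be $c_\mu e_l^T$. Write $H=\sum_{\mu,l}\mu\,h_{\mu,l}e_l^T$ with constant columns $h_{\mu,l}\in\bR^m$, and let the block column of $B_H$ in position $(\mu,l)$ be $h_{\mu,l}b_\mu$. By Lemma~\ref{monomial}, on $S$ we have
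\[B_HA^{-1}C=\sum_{\mu,l}h_{\mu,l}\bigl(b_\mu A_\mu^{-1}c_\mu\bigr)e_l^T=H.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We start with part (a). Take $d$, $D_z$, $H_z$ and $G_z$ from Lemma~\ref{approximation}. Apply Lemma~\ref{universal} with $m\times n$ the size of the matrices in $V_k$ to get $t$, $A$ and $C$, and write $B_z=B_{H_z}$. The matrix $B_z$ depends continuously on $z$ and vanishes when $F_z$ is linear.

Suppose first that the series is rectangular. The homotopy has three stages. In the first we move from $\sigma^tF_z=F_z\oplus\gamma^{\oplus t}$ to $G_z\oplus\gamma^{\oplus t}$ along a segment. In the second we move to $G_z\oplus A$ by deforming the lower block through pivots. In the third we use
\[L_{z,\tau}=\begin{pmatrix}D_z+(1-\tau^2)H_z&\tau B_z\\-\tau C&A\end{pmatrix},\qquad 0\le\tau\le1.\]
The first two stages stay in $\Odd_{k+tp}$ by Lemma~\ref{approximation} and the invertibility of pivots. The map $L_{z,\tau}$ is odd, and on $S$ the Schur complement of $A$ in it is
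\[D_z+(1-\tau^2)H_z+\tau^2B_zA^{-1}C=G_z.\]
By~\eqref{schur} we get $\rk L_{z,\tau}(x)=tp+\rk G_z(x)>k+tp$. So the third stage also stays in $\Odd_{k+tp}$. It begins at $L_{z,0}=G_z\oplus A$ and ends at $L_{z,1}$, all four blocks of which are linear. If $F_z$ is linear, then $H_z=0$ and $G_z=D_z=F_z$, so all three stages consist of linear maps.

Now let the series be $\ep$-symmetric, so that $D_z^T=\ep D_z$ and $H_z^T=\ep H_z$. For a pivot $A'$ set
\[\widehat{A'}=\begin{pmatrix}0&\ep A'^T\\A'&0\end{pmatrix},\qquad\text{so that}\qquad
\widehat{A'}^{-1}=\begin{pmatrix}0&A'^{-1}\\\ep(A'^T)^{-1}&0\end{pmatrix}.\]
For $A'=\gamma^{\oplus t}$ the matrix $\widehat{A'}$ turns into $\Gamma^{\oplus t}$ after a simultaneous permutation of rows and columns. We may apply this fixed permutation to the entire homotopy, so we ignore it. As before, the first two stages lead from $\sigma^tF_z$ to $G_z\oplus\widehat A$. For the third stage we take the $\ep$-symmetric matrices
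\[L_{z,\tau}=\begin{pmatrix}D_z+(1-\tau^2)H_z&\tau B_z&-\frac12\ep\tau C^T\\[2pt]\ep\tau B_z^T&0&\ep A^T\\[2pt]-\frac12\tau C&A&0\end{pmatrix}.\]
On $S$ the Schur complement of $\widehat A$ equals
\[D_z+(1-\tau^2)H_z+\tfrac12\tau^2B_zA^{-1}C+\tfrac12\ep\tau^2\bigl(B_zA^{-1}C\bigr)^T=G_z.\]
The argument is concluded as in the rectangular case, and part (a) is proved.

For part (b) apply part (a) with $Z$ a disc. When the disc is a point we obtain surjectivity for $j=0$. For a disc of positive dimension whose boundary is mapped to a space of linear maps, we see that a stabilization of the disc can be pushed into the linear maps by a homotopy of maps of pairs. For the interval this gives injectivity for $j=0$. In general it shows that every element of a relative homotopy set of $(\Odd_{k+tp},\Lin_{k+tp})$ becomes trivial after stabilization. The claim for $j\ge1$ follows by passing to the limit in the exact sequences of these pairs.

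For part (c) call a residue class modulo $p$ \emph{good} if it contains some $k$ with $\Odd_k\neq\varnothing$. By part (a) a good class contains some $k'$ with $\Lin_{k'}\neq\varnothing$. Applying $\sigma$ shows that $\Lin_k\ne\varnothing$ for all $k\ge k'$ in this class. Choose such a $k'$ in each good class and let $k_0$ exceed all of them. For $k\ge k_0$ both spaces are nonempty if the class of $k$ is good, and both are empty otherwise.
\end{proof}

\begin{remark}\label{effective}
The construction is explicit once a polynomial map is given. For an $m\times n$ matrix of forms of degree $2d+1$ it uses $t=nd\binom{r+2d}{2d+1}$ stabilizations. The only ineffective ingredient of $k_0$ is thus the degree needed to approximate one odd map in each good residue class.
\end{remark}

\section{Bilinear maps from vector bundles}\label{bilinear}

A bilinear map $f:\bR^r\times\bR^s\to\bR^{s+e}$ can be written as $f(x,y)=L(x)y$ for a linear $(s+e)\times s$ matrix $L$. It is nonsingular if and only if $L$ has rank $s$ everywhere on $S$. This means that $L\in\Lin_{s-1}$ for the rectangular series with $a=e+1$ and $b=1$. By the \emph{cokernel} of a nonsingular map $f$ we mean that of $L$.

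\begin{theorem}\label{mainbilinear}
\hfill
\begin{enumerate}[label=(\alph*)]
\item Let $E$ be a real vector bundle of rank $e$ over $\RP^{r-1}$. The integers $s$ with $[E]=-s\la$ form a residue class modulo $N$. For all sufficiently large $s$ in this class there exists a nonsingular bilinear map $\bR^r\times\bR^s\to\bR^{s+e}$ with cokernel isomorphic to $E$.
\item One has $r\#s\ge s+\gd(-s\la)$ for all $s\ge1$. There exists $s_0=s_0(r)$ such that equality holds for all $s\ge s_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first claim in (a) is part (b) of Theorem~\ref{classical}. Choose $s_1\ge r$ in this residue class. By Proposition~\ref{topological} there exists $F\in\Odd_{s_1-1}$ with cokernel $E$. Stabilization adds an invertible block and does not change the cokernel. By part (a) of Theorem~\ref{main} some $\sigma^tF$ is connected to a linear map $L$ by a path of odd maps of full column rank. Hence the cokernel of $L$ is isomorphic to $E$. The stabilizations of $L$ provide the required maps for all $s\ge s_1+tN$ in the class.

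The inequality in (b) is the classical bound: by Proposition~\ref{topological} the cokernel of a nonsingular map to $\bR^{r\#s}$ has rank $r\#s-s$ and represents $-s\la$. To obtain the equality choose a representative of least rank for each of the $N$ elements of $\widetilde{KO}(\RP^{r-1})$ and apply part (a) to these finitely many bundles.
\end{proof}

\begin{example}
The geometric dimension takes values between $0$ and $r-1$, and at both ends the formula is classical and holds for all $s$. It equals $0$ exactly when $N$ divides $s$, and then the required map is a direct sum of copies of $\gamma$. When it equals $r-1$, the bound $r+s-1$ is attained by the multiplication of real polynomials of degrees less than $r$ and $s$. Theorem~\ref{mainbilinear} covers all the values in between.
\end{example}

The theorem can also be read in the opposite direction.

\begin{cor}\label{immersions}
\hfill
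\begin{enumerate}[label=(\alph*)]
\item For every $\alpha\in\widetilde{KO}(\RP^{r-1})$ the number $\gd(\alpha)$ is the minimum of $r\#s-s$ over all $s\ge1$ with $-s\la=\alpha$.
\item Let $e\ge1$. The space $\RP^{r-1}$ immerses into $\bR^{r-1+e}$ if and only if there exists a nonsingular bilinear map $\bR^r\times\bR^s\to\bR^{s+e}$ for some $s\ge1$ congruent to $r$ modulo $N$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (a) is immediate from part (b) of Theorem~\ref{mainbilinear}. The tangent bundle of $\RP^{r-1}$ has class $r\la$. By Hirsch's theorem (\cite{Hir}) an immersion of codimension $e\ge1$ exists if and only if $\gd(-r\la)\le e$. So (b) follows from (a).
\end{proof}

We now consider spaces of constant rank. Suppose that a linear $(k+a)\times(k+b)$ matrix has rank exactly $k$ everywhere on $S$. Its kernel $K$ and cokernel $E$ have ranks $b$ and $a$ and fit into an exact sequence
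\[0\to K\to(k+b)\xi\to\bR^{k+a}\to E\to0.\]
Consequently,
\begin{equation}\label{difference}
[K]-[E]=(k+b)\la.
\end{equation}
This is the restriction used in~\cite{Me,LY}. For large $k$ it is the only one.

\begin{theorem}\label{constantrank}
Fix $r\ge2$ and $a,b\ge0$. For all sufficiently large $k$ the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item There exists an $r$-dimensional space of real $(k+a)\times(k+b)$ matrices in which all nonzero elements have rank $k$.
\item There exist bundles $K$ and $E$ over $\RP^{r-1}$ of ranks $b$ and $a$ satisfying~\eqref{difference}.
\end{enumerate}
\end{theorem}
\begin{proof}
We have seen that (i) implies (ii). Condition (ii) depends only on $k$ modulo $N$. So it suffices to fix $K$ and $E$ and to prove (i) for all large $k$ satisfying~\eqref{difference}.

Theorem~\ref{mainbilinear} provides linear matrices $L_1$ and $L_2$ of sizes $(s_1+a)\times s_1$ and $(s_2+b)\times s_2$ which have full column rank on $S$ and cokernels $E$ and $K\otimes\xi$. The transpose $L_2^T$ defines a surjective morphism $(s_2+b)\xi\to\bR^{s_2}$. Its kernel is the tensor product of $\xi$ with the orthogonal complement of the image of $L_2$, and is therefore isomorphic to $K$. Thus $L_1\oplus L_2^T$ has constant rank $k_1=s_1+s_2$, size $(k_1+a)\times(k_1+b)$, kernel $K$ and cokernel $E$. In particular, $k_1$ satisfies~\eqref{difference}. Any $k\ge k_1$ satisfying~\eqref{difference} differs from $k_1$ by a multiple of $N$, and we reach it by adding copies of $\gamma$.
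\end{proof}

\begin{remark}
The proof shows that any two real vector bundles over $\RP^{r-1}$ occur as the kernel and the cokernel of one linear space of real matrices of constant rank.
\end{remark}

\section{The converse of the odd degree theorem}\label{odddegree}

In this section we use the setting and notation of Subsection~\ref{determinantal}. The codimension $\nu$ does not depend on $k$, and we set $r=\nu+1$.

\begin{theorem}\label{mainparity}
\hfill
\begin{enumerate}[label=(\alph*)]
\item Fix $a,b\ge1$ and let $k$ be sufficiently large. Every $(ab+1)$-dimensional space of real $(k+a)\times(k+b)$ matrices contains a nonzero matrix of rank at most $k$ if and only if the number of plane partitions in an $a\times b\times k$ box is odd.
\item Fix $q\ge2$ and let $n$ be sufficiently large with $n-q$ even. Every $\bigl(\binom q2+1\bigr)$-dimensional space of real skew-symmetric $n\times n$ matrices contains a nonzero matrix of rank at most $n-q$ if and only if $n\equiv\pm q\pmod{2^{\lceil\log_22q\rceil}}$.
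\end{enumerate}
\end{theorem}

In view of Theorem~\ref{main} the task is to construct an odd map $S^\nu\to U_k$ when $\deg X_k$ is even. We first find the lowest homotopy group of $U_k$. Let $\Sigma\subset V_k$ be the set of matrices of rank exactly $k$. It is a smooth submanifold of codimension $\nu$.

\begin{lemma}\label{fiber}
Let $\nu\ge2$. The space $U_k$ is $(\nu-2)$-connected, and the group $\pi=\pi_{\nu-1}(U_k)$ is isomorphic to $\bZ$ or $\bZ/2$. The linking number with $\Sigma$ modulo $2$ defines a surjection $\pi\to\bZ/2$.
\end{lemma}
\begin{proof}
Let $W=U_k\cup\Sigma$. The complements of $U_k$ and $W$ in $V_k$ are closed and are finite unions of submanifolds consisting of matrices of a fixed rank. The first complement has codimension $\nu$. The second has codimension $(a+1)(b+1)$ or $\binom{q+2}2$, which is at least $\nu+3$. By general position $U_k$ is $(\nu-2)$-connected and $W$ is $(\nu+1)$-connected.

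Next, $\Sigma$ is connected. Indeed, it is a single orbit of $GL_{k+a}(\bR)\times GL_{k+b}(\bR)$ in the rectangular case and of $GL_{k+q}(\bR)$ in the skew-symmetric case. It contains a matrix with zero last row and zero last column. This matrix is fixed by changing the sign of the last basis vector on either side, so its stabilizer meets every component of the group.

The manifold $\Sigma$ is closed in $W$. The exact sequence of the pair and the Thom isomorphism give
\[H_{\nu-1}(U_k)\simeq H_\nu(W,U_k)\simeq H_0(\Sigma;\mathcal O),\]
where $\mathcal O$ is the orientation system of the normal bundle of $\Sigma$. The last group is $\bZ$ or $\bZ/2$. It is generated by the class of a small sphere linking $\Sigma$ once, which gives the required surjection.

It remains to identify $\pi$ with $H_{\nu-1}(U_k)$. For $\nu\ge3$ this is the Hurewicz theorem. The value $\nu=2$ occurs only in the rectangular case with $\{a,b\}=\{1,2\}$. Then $U_k$ is homotopy equivalent to $SO(k+2)$, so its fundamental group is abelian and coincides with $H_1(U_k)$.
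\end{proof}

\begin{proposition}\label{obstruction}
If $\deg X_k$ is even, then there exists an odd map $S^\nu\to U_k$.
\end{proposition}
\begin{proof}
Suppose first that $\nu=1$. In the rectangular case $X_k$ is given by the determinant and the size of the matrices is even. We can take $x_1I+x_2J$, where $J^2=-I$. In the skew-symmetric case $X_k$ is given by the Pfaffian and the size is divisible by $4$. We can take the matrix of multiplication by the quaternion $x_1\mathbf i+x_2\mathbf j$.

Let $\nu\ge2$. The group $\bZ/2$ acts on $U_k$ by the change of sign. Consider the associated bundle with fiber $U_k$ over $\RP^\infty$. Its sections over $\RP^\nu$ are the odd maps $S^\nu\to U_k$. By Lemma~\ref{fiber} and obstruction theory (\cite[Section 35]{St}) the bundle has a primary obstruction class $o\in H^\nu(\RP^\infty;\underline\pi)$, where $\underline\pi$ is a local system with fiber $\pi$. A section over $\RP^\nu$ exists if and only if the restriction $o'\in H^\nu(\RP^\nu;\underline\pi)$ of this class is zero. We use two properties of $o'$.

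First, $2o'=0$. This is because $H^\nu(\RP^\infty;\underline\pi)$ is a cohomology group of $\bZ/2$ in positive degree and is annihilated by $2$.

Second, the image of $o'$ in $H^\nu(\RP^\nu;\bZ/2)$ is zero. To see this choose a generic linear embedding $L:\bR^{\nu+1}\to V_k$. The corresponding complex projective subspace meets $X_k$ transversally in $\deg X_k$ smooth points. The non-real ones come in conjugate pairs, so the number of real ones is even. Triangulate $\RP^\nu$ so that these real points lie in the interiors of $\nu$-simplices. Then $L$ is a section of our bundle over the $(\nu-1)$-skeleton. Its obstruction cocycle represents $o'$ and assigns to a $\nu$-simplex the class in $\pi$ of the restriction of $L$ to the boundary. By transversality the linking number of this class with $\Sigma$ is congruent modulo $2$ to the number of real intersection points in the simplex. The sum over all simplices is even, which proves the claim.

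By Poincar\'e duality $H^\nu(\RP^\nu;\underline\pi)$ is the group of coinvariants of $\pi$ under an action of $\bZ/2$. Hence it is isomorphic to $\bZ$ or $\bZ/2$. In the former case $o'=0$ by the first property. In the latter case note that the map $H^\nu(\RP^\nu;\underline\pi)\to H^\nu(\RP^\nu;\bZ/2)$ is surjective, since $\underline\pi\to\bZ/2$ is surjective and $\nu$ is the top degree. This map is then an isomorphism, and $o'=0$ by the second property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainparity}]
In part (b) set $k=n-q$. By parts (a) and (b) of Theorem~\ref{degrees} we need to show in both cases that for large $k$ the space $\Lin_k$ is empty if and only if $\deg X_k$ is odd. If the degree is odd, then $\Lin_k$ is empty by part (c) of Theorem~\ref{degrees}. If it is even, then $\Odd_k$ is nonempty by Proposition~\ref{obstruction}. Since $r=\nu+1$ and the series are fixed, part (c) of Theorem~\ref{main} shows that $\Lin_k$ is then nonempty as soon as $k\ge k_0$.
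\end{proof}

\begin{remark}
Proposition~\ref{obstruction} holds for every $k$. So if Theorem~\ref{mainparity} fails for some small size, the failure cannot be detected by odd maps. We do not know whether such a failure occurs.
\end{remark}

\begin{remark}
It would be useful to estimate the threshold $s_0(r)$ in Theorem~\ref{mainbilinear}. By Remark~\ref{effective} it suffices to bound the degrees of polynomial solutions to the generalized vector field problem over $\RP^{r-1}$. This is a question in quantitative homotopy theory which no longer involves bilinear maps.
\end{remark}

\end{document}
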